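\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pp}{{\perp\!\perp}}

\title[Quadrangles with a nontrivial flag kernel]{Kantor's conjecture for quadrangles\\ with a nontrivial flag kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Kantor's conjecture from 1991 in the case where a flag stabilizer acts unfaithfully on the neighbors of the flag: a finite thick flag-transitive generalized quadrangle is classical as soon as one nontrivial automorphism fixes all points on a line and all lines through a point of that line. We deduce that a finite thick generalized quadrangle is classical if every root of one type admits a nontrivial elation, with no assumption on transitivity or on the orders of these elations. This contains the theorems of Ealy and of Feng and Thas on central symmetries. The proofs do not use the Classification of Finite Simple Groups.
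\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

There is no classification of finite generalized quadrangles, and a basic problem is to decide how few automorphisms suffice to recognize the classical ones. (In this paper ``classical'' includes ``dual classical''.) By the work of Fong and Seitz \cite{FS}, the Moufang condition suffices. It asks that the elations of each root act transitively on the apartments containing that root. J.~A.~Thas, Payne and Van Maldeghem \cite{TPVM} showed that it is enough to ask this for one of the two types of roots, and K.~Thas and Van Maldeghem \cite{TVM} showed that it is enough to ask that the linewise stabilizer of each point be transitive on the opposite points. In all these results the local groups are assumed to be large. For finite projective planes, one has known since the 1950s that they need only be nontrivial. Gleason \cite{Gleason} proved that a plane with a nontrivial elation for each flag is Desarguesian, and Wagner \cite{Wagner} proved the same for a point-transitive plane with a single nontrivial perspectivity.

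The theorems of this strength for quadrangles concern symmetries, which are a very special kind of root elation. Walker \cite{Walker} studied groups containing both central and axial symmetries. Ealy \cite{Ealy} classified the quadrangles with an involutory symmetry about each point, using Aschbacher's work on odd transpositions, and conjectured the analogue for odd primes. Feng and Thas \cite{FT} recently proved this conjecture and went further: a nontrivial symmetry about each point forces the quadrangle to be classical. Their proof rests on the Classification of Finite Simple Groups (CFSG) and on detailed information about maximal subgroups of groups of Lie type.

Behind this work stands Kantor's conjecture \cite{Kantor}: up to duality, the only nonclassical finite flag-transitive quadrangles are two examples of orders $(3,5)$ and $(15,17)$. With the help of CFSG, it has been verified for groups that are distance-transitive on points \cite{BVM}, antiflag-transitive \cite{BLS1} or locally $2$-transitive \cite{BLS2}, and, by Burness, Feng and Lu \cite{BFL}, for groups that are primitive on both points and lines. Define the \emph{kernel} of a flag $(p,L)$ to be the group of automorphisms that fix every line through $p$ and every point on $L$. It contains all root elations whose root has $p$ and $L$ in its interior. In \cite[Section~7]{FT}, the locally primitive case of Kantor's conjecture is divided into two open cases, according as this kernel is trivial or a nontrivial group of prime power order. Our first goal is to settle the second case, and we do so with no primitivity assumption, local or global.

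\medskip
\texttt{First Main Result.}\quad
Let $\cS$ be a finite thick generalized quadrangle with a flag-transitive automorphism group. If some nontrivial automorphism fixes every point on a line $L$ and every line through a point of $L$, then $\cS$ is classical.

\medskip
In particular, one nontrivial root elation makes a flag-transitive quadrangle classical. The case of a trivial kernel, which includes the two exceptional examples, remains open. We then drop transitivity and obtain an analogue of Gleason's theorem.

\medskip
\texttt{Second Main Result.}\quad
Let $\cS$ be a finite thick generalized quadrangle. Suppose that for each point $p$ and any two lines $L,M$ through $p$, some nontrivial automorphism fixes every line through $p$ and every point on $L$ or $M$. Then $\cS$ is classical.

\medskip
This is the half Moufang condition with ``transitive'' replaced by ``nontrivial''. A symmetry about $p$ satisfies the requirement for all pairs $L,M$ at once, so both main results of \cite{FT} are special cases.

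We use neither CFSG nor the theorems of \cite{Ealy,FT}. Our aim throughout is to produce full root groups, after which \cite{TPVM,FS} apply. There are two main tools. The first is an eigenvalue inequality for orbits on the points opposite a given point, which plays the role of Gleason's counting argument. It refines the estimate used by Brouwer \cite{Brouwer} to prove that such sets are connected. The second is the observation that certain orbit lengths cannot decrease along a path, so that they must be constant around an apartment. Our use of subnormal subgroups follows the Thompson--Wielandt argument (cf.\ \cite{vanBon}), and the abelian groups in Section~\ref{sec:without} are borrowed from the amalgam method \cite{DS}.

\medskip
{\bf The present paper}.\quad
Section~\ref{sec:not} contains notation and basic lemmas. In Section~\ref{sec:outline} we divide the First Main Result into two theorems and prove the eigenvalue inequality. Section~\ref{sec:with} treats quadrangles with symmetries, and gives along the way an elementary proof of Ealy's conjecture. Section~\ref{sec:without} shows that symmetries must exist. In Section~\ref{sec:general} we prove the Second Main Result, and in Section~\ref{sec:app} we return to locally primitive quadrangles.

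\section{Description of the problem and notation}\label{sec:not}

Throughout, $\cS$ is a finite generalized quadrangle of order $(s,t)$ with $s,t\ge2$, and $G=\Aut(\cS)$. We write $\Gamma$ for the incidence graph, and $\Gamma(v)$ for the set of neighbors of a vertex $v$. An \emph{$n$-arc} is a non-backtracking path of length $n$, an \emph{apartment} is an $8$-cycle, and vertices at distance $4$ are \emph{opposite}. Every $5$-arc lies in a unique apartment. We identify a line with its set of points and use the symbol $\perp$ as in \cite{FGQ}, so that $p\in p^\perp$. If $x,y$ are opposite points, the \emph{hyperbolic line} $\{x,y\}^\pp$ consists of pairwise opposite points. Groups act on the right, $[g,h]=g^{-1}g^h$, the letter $r$ denotes a prime, and $O_r(X)$ is the largest normal $r$-subgroup of $X$.

For a vertex $v$, let $D_v$ be the group of automorphisms fixing every neighbor of $v$. Let $E_v$ be the group of \emph{symmetries} about $v$, that is, of automorphisms fixing every vertex at distance at most $2$ from $v$. For an edge $vw$ and a $2$-arc $(u,v,w)$ we put
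\[
K_{vw}=D_v\cap D_w,\qquad U(u,v,w)=D_u\cap D_v\cap D_w .
\]
Thus $K_{vw}$ is a flag kernel and $U(u,v,w)$ is a group of \emph{root elations}. Both $D_v$ and $D_w$ are normal in the flag stabilizer $G_{vw}$. Hence
\begin{equation}\label{eq:Or}
O_r(K_{vw})=O_r(D_v)\cap D_w=O_r(D_v)\cap O_r(D_w).
\end{equation}

We need the following standard facts, for which see \cite[Sections 1.2 and 1.9]{FGQ} and \cite[Theorem~4.4.2]{VM}.
\begin{enumerate}
\item[(F1)] (Higman) We have $t\le s^2$.
\item[(F2)] The collinearity graph has eigenvalues $s(t+1)$, $s-1$ and $-t-1$, the first being simple.
\item[(F3)] (Benson) If an automorphism fixes $f_0$ points and maps $f_1$ other points to collinear points, then $(t+1)f_0+f_1\equiv st+1\pmod{s+t}$.
\item[(F4)] An element of $K_{vw}$ fixing an apartment through $vw$ is trivial.
\end{enumerate}
By (F4), if $p,x$ are distinct points of a line $L$, then $U(p,L,x)$ acts freely on $M\setminus\{p\}$ for each line $M\ne L$ through $p$. So $|U(p,L,x)|\le s$.

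\begin{theorem}[\cite{TPVM,FS}; see also \cite{Tent,TW}]\label{thm:half}
If $|U(p,L,x)|=s$ for every line $L$ and all distinct points $p,x$ of $L$, then $\cS$ is classical.
\end{theorem}

\begin{lemma}[Gleason \cite{Gleason}]\label{lem:gleason}
Let $R,R'$ be $r$-subgroups of a finite group acting on a finite set. If $\omega$ is the only fixed point of $R$ and $\omega'$ is the only fixed point of $R'$, then $\omega$ and $\omega'$ are in the same $\la R,R'\ra$-orbit.
\end{lemma}
\begin{proof}
The orbit of $\omega$ has size $1$ modulo $r$, so it contains a fixed point of $R'$.
\end{proof}

\subsection{Elements of a flag kernel}
We say that $g\in K_{vw}$ \emph{points to $v$} if, for every $u\in\Gamma(w)\setminus\{v\}$, the only neighbor of $u$ fixed by $g$ is $w$.

\begin{lemma}\label{lem:point}
Let $1\ne g\in K_{vw}$.
\begin{enumerate}
\item[(a)] The element $g$ points to $v$ or to $w$ (possibly to both).
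\item[(b)] If $g$ points to $v$, then every element of $G_w$ commuting with $g$ fixes $v$.
\item[(c)] If $g$ points to $v$, then $g$ fixes no vertex at distance more than $2$ from $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Otherwise $g$ fixes a $5$-arc with middle edge $vw$, and hence an apartment through $vw$. This contradicts (F4).

(b) If $h\in G_w$ commutes with $g$, then $g\in D_{v^h}$. But $g\notin D_u$ for $u\in\Gamma(w)\setminus\{v\}$.

(c) If $g$ fixes a vertex opposite $v$, then it fixes all neighbors of that vertex. So suppose that $g$ fixes a vertex $c$ at distance $3$ from $v$. The path from $v$ to $c$ is fixed, so it does not pass through $w$. Therefore $c$ is opposite $w$, and $g$ fixes all paths of length $4$ from $w$ to $c$. This is impossible, as $g$ points to $v$.
\end{proof}

By (a), every nontrivial element of $U(u,v,w)$, and in particular of $E_v$, points to $v$.

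An \emph{atom} of a finite group $X$ is a minimal nontrivial subnormal subgroup. Atoms are simple. An atom of order $r$ lies in $O_r(X)$, and a nonabelian atom centralizes each normal subgroup that does not contain it \cite[6.3.1, 6.5.2]{KS}. So every atom whose order is not $r$ centralizes $O_r(X)$. Since $E_v\unlhd U(u,v,w)\unlhd K_{vw}$, the atoms of $E_v$ and of $U(u,v,w)$ are atoms of $K_{vw}$.

\begin{lemma}\label{lem:atom}
Let $(u,w,v)$ be a $2$-arc, and let $C$ be an atom of $K_{vw}$ containing an element that points to $v$.
\begin{enumerate}
\item[(a)] If $D_u$ moves $v$, then $C$ has prime order.
\item[(b)] If $|C|\ne r$, then $C$ centralizes $O_r(D_u)$, and $O_r(D_u)$ fixes $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
As $K_{vw}\unlhd D_w\unlhd G_{uw}$, the group $C$ is an atom of $G_{uw}$. It is not contained in the normal subgroup $D_u$. Both claims now follow from the facts just quoted and Lemma~\ref{lem:point}(b).
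\end{proof}

\section{Outline of the proof of the first main result}\label{sec:outline}

Up to duality, the First Main Result is the combination of the next two theorems. They are proved in Sections \ref{sec:with} and \ref{sec:without}.

\begin{theorem}\label{thm:with}
If $E_x\ne1$ for every point $x$, then $\cS$ is classical.
\end{theorem}

\begin{theorem}\label{thm:without}
If $G$ is flag-transitive and the flag kernels are nontrivial, then $E_v\ne1$ for some vertex $v$.
\end{theorem}

Theorem~\ref{thm:with} is due to Ealy \cite{Ealy} and to Feng and Thas \cite{FT}. We give a new proof, so that our results do not depend on CFSG. Both theorems need the following inequality.

\begin{proposition}\label{prop:eig}
Let $p,z$ be opposite points, let $R\le D_p$, and put $O=z^R$. Let $N_0,\dots,N_t$ be the lines through $z$, and let $x_i$ be the point of $N_i$ collinear with $p$. Put $k_i=|N_i\cap O|$ and $a_i=|x_i^R|$. Then
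\begin{equation}\label{eq:eig}
\sum_{i=0}^t(k_i-1)-(s-1)\ \le\ \frac{|O|}{s^2}\Big(s-1-\sum_{i=0}^t\Big(\frac{s}{a_i}-1\Big)\Big).
\end{equation}
\end{proposition}
\begin{proof}
Let $X$ be the set of the $s^2t$ points opposite $p$. Let $A$ be the adjacency matrix of the collinearity graph induced on $X$, which has valency $(t+1)(s-1)$. If a real function $\varphi$ on $X$ has sum zero, then extending it by zero and using (F2) gives $\la A\varphi,\varphi\ra\le(s-1)\la\varphi,\varphi\ra$.

For $x\in p^\perp\setminus\{p\}$, let $\chi_x$ be the characteristic function of $X\cap x^\perp$. This set has $st$ points. Each of them has $s-1$ neighbors in the set, and each other point of $X$ has $t$. Hence $\varphi_x=\chi_x-1/s$ has sum zero and satisfies $A\varphi_x=(s-1-t)\varphi_x$. If $x,y$ lie on different lines through $p$, then $\la\chi_x,\chi_y\ra=t$, so $\la\varphi_x,\varphi_y\ra=0$. Let $W_i$ be the span of the $\varphi_x$ with $x$ on the line $px_i$. The spaces $W_i$ are pairwise orthogonal.

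Let $f$ be the characteristic function of $O$. Its projection onto the constants has squared norm $c=|O|^2/(s^2t)$. The $s$ sets $X\cap x^\perp$ with $x\in px_i\setminus\{p\}$ partition $X$, and $O$ is spread evenly over $a_i$ of them. So the projection of $f$ onto $W_i$ has squared norm
\[
\frac{|O|^2}{a_ist}-c=c\Big(\frac s{a_i}-1\Big).
\]
Put $m=\sum_i(s/a_i-1)$. Every point of $O$ has $\sum_i(k_i-1)$ neighbors in $O$, whence
\begin{align*}
|O|\sum_i(k_i-1)=\la Af,f\ra&\le(t+1)(s-1)c+(s-1-t)cm+(s-1)(|O|-c-cm)\\
&=(s-1)|O|+tc(s-1-m).
\end{align*}
Dividing by $|O|$ gives \eqref{eq:eig}.
\end{proof}

\begin{corollary}\label{cor:eig}
Suppose that $s\le t$. Let $R\le D_p$, and suppose that all $R$-orbits on $p^\perp\setminus\{p\}$ have the same length $a$. If for every $3$-arc $(p,L,x,N)$ some nontrivial element of $R\cap D_L$ fixes $N$, then $a=s$.
\end{corollary}
\begin{proof}
Such an element does not point to $p$. By Lemma~\ref{lem:point} it points to $L$ and moves every point of $N\setminus\{x\}$. So $k_i\ge2$ for all $i$, and the left side of \eqref{eq:eig} is at least $t+2-s>0$. Now $a$ divides $s$. If $a<s$, then $s/a\ge2$, and the right side of \eqref{eq:eig} is negative.
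\end{proof}

\section{Proof of the first main result: quadrangles with symmetries}\label{sec:with}

In this section we prove Theorem~\ref{thm:with}, so we assume that $E_x\ne1$ for each point $x$. By Lemma~\ref{lem:point}(c), a nontrivial symmetry about $x$ fixes only the points of $x^\perp$ and the lines through $x$. If $x,y$ are distinct collinear points, then $E_x$ and $E_y$ normalize each other and intersect trivially, so they commute. The first lemma refines \cite[8.1.3]{FGQ}.

\begin{lemma}\label{lem:product}
Let $u,u'$ be distinct points, and let $g\in E_u$ and $g'\in E_{u'}$ be nontrivial. Suppose that $w^g=w^{g'}$ for a point $w\notin u^\perp\cap u'^\perp$. Then $u,u',w$ are distinct points of a hyperbolic line, and $gg'^{-1}\in D_w\setminus E_w$. In particular, if $u,u'$ lie on a line $L$, then $gg'$ fixes no point off $L$.
\end{lemma}
\begin{proof}
One of $g,g'$ moves $w$, so both do, and $w$ is opposite $u$ and $u'$. As $g$ fixes $\{u,w\}^\perp$ pointwise, $w^g$ is opposite $w$, and $T=\{w,w^g\}^\perp$ equals $\{u,w\}^\perp$. Likewise $T=\{u',w\}^\perp$. Thus $u,u',w$ lie on the hyperbolic line $T^\perp$, and $T=\{u,u'\}^\perp$. The element $gg'^{-1}$ fixes $w$ and all points of $T$, so it lies in $D_w$. By the same argument, all its fixed points lie in $T\cup T^\perp$. It therefore moves the points of $w^\perp\setminus(T\cup\{w\})$, and this set is not empty.
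\end{proof}

In the next proof, the use of Gleason's lemma in Step 2 is Ealy's (see the appendix of \cite{FT}), and the count in Step 3 is adapted from \cite[Section~6]{FT}.

\begin{proposition}\label{prop:trans}
The group $G$ is transitive on ordered pairs of distinct collinear points. There is a prime $r$ such that $O_r(E_x)\ne1$ and $D_x\ne E_x$ for every point $x$.
\end{proposition}
\begin{proof}
Choose a nontrivial $g_x\in E_x$ for each point $x$, and let $\cW$ be the set of points $x$ with $D_x\ne E_x$.

\emph{Step 1: $\cW$ is not empty.} Suppose otherwise, and fix a flag $(p,N)$. For $x\in p^\perp\setminus N$, the line $N^{g_x}$ is one of the $t$ other lines through $p$. Assume that $N^{g_x}=N^{g_y}$, where $x,y\in p^\perp\setminus N$ are not collinear. Then $g_xg_y^{-1}$ fixes $N$ and a point $q\in\{x,y\}^\perp\setminus\{p\}$. So it fixes the point $w\ne p$ of $N$ collinear with $q$, and Lemma~\ref{lem:product} gives $w\in\cW$, a contradiction.

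Hence, as $L$ runs through the $t$ lines on $p$ other than $N$, the sets $\{N^{g_x}:x\in L\setminus\{p\}\}$ are pairwise disjoint. Each is therefore a singleton. This holds for every $N$, so $g_xg_{x'}^{-1}\in D_p$ for distinct $x,x'\in L\setminus\{p\}$. By Lemma~\ref{lem:product} this element is not in $E_p$, again a contradiction.

\emph{Step 2: if $p\in\cW$, then $G_p$ is transitive on $p^\perp\setminus\{p\}$, and there is a prime $r$ with $O_r(E_y)\ne1$ for all $y$ in this set.} Let $d\in D_p$ move a point $x$ on a line $L$ through $p$. By Lemma~\ref{lem:atom}(a), $E_x$ has an atom $\la g\ra$ of prime order $r$. The commutator $g^{-1}g^d$ lies in $O_r(D_L)\cap D_p$, which is contained in $O_r(D_p)$ by \eqref{eq:Or}. By Lemma~\ref{lem:product} it moves every $y\in p^\perp\setminus L$. Lemma~\ref{lem:atom}(b) shows that the atoms of $E_y$ have order $r$. Repeating the argument with such a $y$ in place of $x$ gives the same conclusion for the points of $L\setminus\{p\}$.

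Now let $x,y\in p^\perp$ be opposite. The groups $O_r(E_x)$ and $O_r(E_y)$ fix $p$ and act on $\{x,y\}^\pp$, with unique fixed points $x$ and $y$. By Lemma~\ref{lem:gleason}, $y\in x^{G_p}$. Any two points of $p^\perp\setminus\{p\}$ are both opposite some third point of this set, so $G_p$ is transitive on it.

\emph{Step 3: if $x\notin\cW$, then $x^G$ contains every point $q$ opposite $x$.} Put $Y=\{x,q\}^\pp\setminus\{x\}$. The points $x^{g_u}$ with $u\in Y$ lie in $Y$, and they are pairwise distinct by Lemma~\ref{lem:product}. So one of them is $q$.

\emph{Step 4.} Take $p\in\cW$, and let $\cO$ be the $G$-orbit containing $p^\perp\setminus\{p\}$. A nontrivial symmetry about a point opposite $p$ maps $p$ to a point $p'$ opposite $p$. A line through $p'$ contains a second point $x$ opposite $p$, and $x\in\cO$. If $x\notin\cW$, then Step 3 gives $p\in x^G$, which is absurd. So $\cO\subseteq\cW$. Applying Step 2 to a point collinear with $p$ now shows that $p\in\cO$. Thus $\cO$ contains all neighbors of each of its points, so it is the whole point set. The proposition follows from Step 2.
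\end{proof}

Put $Z_x=Z(O_r(E_x))$ and $e=|Z_x|\ge2$. For a flag $(p,L)$ define
\[
H_L=\la Z_x:x\in L\ra,\qquad B_{pL}=H_L\cap D_p .
\]
Then $H_L$ is an abelian $r$-subgroup of $D_L$, it is normal in $G_L$, and $Z_p\le B_{pL}\le K_{pL}$. By Proposition~\ref{prop:trans}, the $D_p$-orbits on $p^\perp\setminus\{p\}$ have a common length $a>1$, which does not depend on $p$. We write $s=ja$.

\begin{lemma}\label{lem:HB}
Let $(p,L)$ be a flag.
\begin{enumerate}
\item[(a)] We have $|B_{pL}|\ge ae$, and $H_L/B_{pL}$ is generated by the images of $j$ groups $Z_x$, one for each $D_p$-orbit on $L\setminus\{p\}$.
\item[(b)] Every $H_L$-orbit on $\Gamma(p)$ has length at most $a$.
\item[(c)] For every $3$-arc $(p,L,x,N)$, some nontrivial element of $B_{pL}$ fixes $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $x\in L\setminus\{p\}$ and $1\ne g\in Z_x$. For $d\in D_p$ we have $g^{-1}g^d\in B_{pL}$, so $Z_{x^d}\le Z_xB_{pL}$. This proves the second claim. If $x^d\ne x^{d'}$, then $g^d$ and $g^{d'}$ are distinct modulo $Z_p$ by Lemma~\ref{lem:product}. So $B_{pL}$ contains at least $a$ cosets of $Z_p$.

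(b) Let $M\ne L$ be a line through $p$, and let $y\in M\setminus\{p\}$. Take $1\ne g\in Z_y$ and $d\in D_p$ with $y^d\ne y$. Then $k=g^{-1}g^d$ lies in $D_p$, and its fixed points are exactly the points of $M$. As $H_L$ is abelian and normalized by $k$, the map $h\mapsto[k,h]$ is a homomorphism $H_L\to B_{pL}$. Now $[k,h]$ fixes $y$ if and only if $k^h$ does, that is, if and only if $M^h=M$. Hence $|M^{H_L}|\le|y^{B_{pL}}|\le a$.

(c) By (b), applied to the flag $(x,L)$, we have $|N^{B_{pL}}|\le a<|B_{pL}|$.
\end{proof}

\begin{proposition}\label{prop:as}
We have $a=s$.
\end{proposition}
\begin{proof}
If $s\le t$, apply Corollary~\ref{cor:eig} with $R=D_p$, using Lemma~\ref{lem:HB}(c). So assume that $s>t$.

Let $L,L'$ be opposite lines meeting a line $M$, and take $N\in\{L,L'\}^\perp\setminus\{M\}$. Put $p=L\cap M$. By Lemma~\ref{lem:HB}(c), a nontrivial $r$-element of $K_{pL}$ fixes $N$. It points to $L$, so $L$ is the only line of $\{M,N\}^\perp$ that it fixes. There is a similar element for $L'$, so $L'\in L^{G_M}$ by Lemma~\ref{lem:gleason}. As in Step 2 above, $G_M$ is transitive on the lines other than $M$ that meet $M$.

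Consequently, for any line $L$, all orbits of $H_L$ on the other lines meeting $L$ have the same length. For a $3$-arc $(L,x,N,y)$, the group $Z_x\le H_L\cap D_x$ fixes $y$. By the dual of Corollary~\ref{cor:eig}, $H_L$ is transitive on $\Gamma(x)\setminus\{L\}$ for each $x\in L$. Since $H_L$ is abelian, the stabilizer of $N$ in $H_L$ is $B_{xL}$. With Lemma~\ref{lem:HB}(b) we obtain
\[
|H_L:B_{xL}|=t\le a,\qquad |y^{H_L}|\le ta .
\]

Let $O$ be an $H_L$-orbit of lines opposite $L$, and let $y_0,\dots,y_s$ be the points of one of these lines. Let $k_i$ be the number of lines of $O$ through $y_i$, and put $k=\min k_i$. Then $k\ge e$, because $Z_x$ acts freely on $O$ and fixes $y_i$ when $x\in L$ is collinear with $y_i$. Also $|O|=k_i|y_i^{H_L}|$ for each $i$, so $|O|\le kta$. The dual of \eqref{eq:eig}, in which now $a_i=t$ for all $i$, yields
\begin{equation}\label{eq:small}
(s+1)(k-1)\le(t-1)\Big(1+\frac{ka}{t}\Big).
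\end{equation}
The right side is less than $t+ka\le(k+1)a$. Therefore $j(k-1)<k+1$.

Suppose that $j>1$. Then $j=k=2$, and so $e=2$. Lemma~\ref{lem:HB}(a) gives $t\in\{2,4\}$. For $t=2$, inequality \eqref{eq:small} reads $2a+1\le a+1$, which is false. For $t=4$ it gives $a\le4$, so $a=4$ and $s=8$. A nontrivial symmetry about a point then has $f_0=41$ and $f_1=0$, and (F3) gives $205\equiv33\pmod{12}$, which is also false. Hence $j=1$.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:with}. Let $p,x$ be distinct points of a line $L$. Since $j=1$, Lemma~\ref{lem:HB}(a) for the flag $(x,L)$ gives $H_L=Z_pB_{xL}$. By Dedekind's law, $B_{pL}=Z_p(B_{pL}\cap B_{xL})$. Thus
\[
|U(p,L,x)|\ge|B_{pL}\cap B_{xL}|\ge|B_{pL}|/e\ge a=s,
\]
and $\cS$ is classical by Theorem~\ref{thm:half}.\qed

\section{Proof of the first main result: quadrangles without symmetries}\label{sec:without}

We begin with some preparations that need no hypothesis on $\cS$. For a given prime $r$, put
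\[
A_v=Z(O_r(D_v)),\qquad A_{vw}=A_v\cap A_w
\]
for each vertex $v$ and each edge $vw$. These groups have the following properties.
\begin{enumerate}
\item[(A1)] If $O_r(K_{vw})\ne1$, then $A_{vw}\ne1$.
\item[(A2)] For $z\in A_w$, the map $h\mapsto[z,h]$ is a homomorphism $A_v\to A_{vw}$.
\item[(A3)] The group $A_w$ centralizes $A_v\cap D_w$.
\end{enumerate}
For (A1), note that $O_r(K_{vw})$ is normal in the $r$-group $O_r(D_v)O_r(D_w)$, and so meets its center nontrivially. Property (A2) holds since $A_v$ and $A_w$ are abelian and normalize each other. Property (A3) follows from \eqref{eq:Or}.

The next lemma will be used again in Section~\ref{sec:general}.

\begin{lemma}\label{lem:alpha}
Let $(p,L)$ be a flag such that $G_L$ is transitive on $L$, and put $\Omega=L^{G_p}$. Suppose that $A_{pL}\ne1$, and that each element of $A_{pL}$ fixes a point other than $p$ on some line of $\Omega\setminus\{L\}$. Then $A_{pM}=A_{pL}$ for all $M\in\Omega$.
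\end{lemma}
\begin{proof}
Put $e=|A_{pL}|$. All flags $(y,M)$ with $M\in\Omega$ and $y\in M$ are in one $G$-orbit. By hypothesis and Lemma~\ref{lem:point}(a), each nontrivial element of $A_{yM}$ points to $y$. Hence the groups $A_{yM}$, $y\in M$, pairwise intersect trivially, and $A_{yM}$ acts freely on $\Gamma(p)\setminus\{M\}$ if $y\ne p$.

Suppose that the conclusion fails. Below, $L,M$ denote any lines of $\Omega$ with $A_{pL}\ne A_{pM}$, and we take $x\in L\setminus\{p\}$ and $y\in M\setminus\{p\}$. Let $[M]$ be the class $\{N\in\Omega:A_{pN}=A_{pM}\}$.

\emph{Step 1: if $z\in A_{pM}\setminus A_{pL}$, then $w\mapsto[z,w]$ is a bijection $A_{xL}\to A_{pL}$, and $z$ moves $x$.} Suppose that $z$ commutes with a nontrivial $w\in A_{xL}$. The set $\{N\in\Omega:z\in A_{pN}\}$ contains $M$ and is invariant under $\la w\ra$ and $A_{yM}$. By Lemma~\ref{lem:gleason} it contains $L$, a contradiction. So the homomorphism $w\mapsto[z,w]$ is injective, and hence bijective. If $z$ fixed $x$, its image would lie in $A_{xL}\cap A_{pL}=1$.

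\emph{Step 2: no nontrivial $w\in A_{xL}$ stabilizes $[M]$.} The class $[M]$ is invariant under $A_{yM}$. If it were also invariant under $w$, it would contain $L$ by Lemma~\ref{lem:gleason}.

\emph{Step 3: $A_{pL}\cap A_{pM}=1$.} Choose $L,M$ so that $J=A_{pL}\cap A_{pM}$ has the largest possible order, and suppose that $J\ne1$. Take $z\in A_{pM}\setminus J$. By Step 1 there is a nontrivial $w\in A_{xL}$ with $[z,w]\in J$. The group $A_{pM^w}=(A_{pM})^w$ contains $J$, which $w$ centralizes. It also contains $z^w=z[z,w]\in A_{pM}\setminus J$. By the choice of $J$ we get $A_{pM^w}=A_{pM}$, contrary to Step 2.

\emph{Step 4: $t\ge e(e+1)$.} A nontrivial $z\in A_{pM}$ fixes a point other than $p$ on some $N\in\Omega\setminus\{M\}$. By Steps 1 and 3, $N\in[M]$. As $A_{yM}$ acts freely on $[M]\setminus\{M\}$, the class $[M]$ has at least $e+1$ lines. By Step 2 it has $e$ pairwise disjoint images under $A_{xL}$, none of which contains $L$.

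\emph{Step 5: $s\le e$.} Let $B$ be the union of the groups $A_{x'L}$ with $x'\in L$, and let $1\ne w\in A_{xL}$. By Steps 1 and 3, the homomorphism $z\mapsto[w,z]$ from $A_{pM}$ to $A_{pL}$ is injective, and hence bijective. So the coset $wA_{pL}$ consists of the conjugates $w^z\in A_{x^zL}$. Thus $A_{xL}A_{pL}\subseteq B$ for every $x\in L$. Since $G_L$ is transitive on $L$, the set $B$ is closed under multiplication, and is a subgroup of $A_L$. For a nontrivial $z\in A_{pM}$, the homomorphism $B\to A_{pL}$, $w\mapsto[z,w]$, has kernel $A_{pL}$ by Step 1. Therefore $1+(s+1)(e-1)=|B|\le e^2$, which gives $s\le e$.

Steps 4 and 5 give $t>s^2$, contradicting (F1).
\end{proof}

For the rest of this section we suppose that Theorem~\ref{thm:without} is false. So $G$ is flag-transitive, the flag kernels are nontrivial, and $E_v=1$ for every vertex $v$.

\begin{lemma}\label{lem:both}
The prime $r$ can be chosen so that, for each edge $vw$, the group $A_{vw}$ contains an element pointing to $v$ and an element pointing to $w$.
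\end{lemma}
\begin{proof}
Let $C$ be an atom of $K_{vw}$. We may assume that some element of $C$ points to $v$. If $C$ is nonabelian, then $D_u$ fixes $v$ for all $u\in\Gamma(w)$, by Lemma~\ref{lem:atom}(a). By flag-transitivity, $D_u$ then fixes every vertex at distance $2$ from $u$. This gives $E_u=D_u\ne1$, a contradiction. So $C$ has prime order $r$, and $A_{vw}\ne1$ by (A1).

Let $(p,L)$ be a flag. If no element of $A_{pL}$ points to $L$, then Lemma~\ref{lem:alpha} applies with $\Omega=\Gamma(p)$, and gives $A_{pL}\le E_p=1$. This contradiction and its dual prove the lemma.
\end{proof}

\begin{lemma}\label{lem:orbits}
There is an integer $b>1$ such that, for every $3$-arc $(v_0,v_1,v_2,v_3)$, the orbits of $v_3$ under $A_{v_0v_1}$ and under $A_{v_1}$ both have length $b$.
\end{lemma}
\begin{proof}
Write $b(v_0,\dots,v_3)$ for the length of the first orbit. It exceeds $1$, since $A_{v_0v_1}$ contains an element pointing to $v_0$. Extend the arc to a $4$-arc $(v_0,\dots,v_4)$, and choose $z\in A_{v_2v_3}$ pointing to $v_3$. For $h\in A_{v_1}$, the conjugate $z^h\in K_{v_2v_3^h}$ points to $v_3^h$. So $z^h$ fixes $v_4$ if and only if $v_3^h=v_3$. Thus, under the homomorphism $A_{v_1}\to A_{v_1v_2}$ given by $h\mapsto[z,h]$, the stabilizer of $v_3$ is the preimage of the stabilizer of $v_4$. Hence
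\[
b(v_0,\dots,v_3)\le|v_3^{A_{v_1}}|\le b(v_1,\dots,v_4).
\]
Every $4$-arc lies in an apartment. Going once around it, we see that both inequalities are equalities. So the function $b$ does not change when a $3$-arc is shifted. Shifting backwards twice shows that $b(v_0,\dots,v_3)$ depends only on $(v_0,v_1)$. By flag-transitivity it depends only on the type of $v_0$, and a single shift changes this type.
\end{proof}

\begin{lemma}\label{lem:spread}
We have $s=t=b=|A_{pL}|$ for each flag $(p,L)$. The $b+1$ groups $A_{pL}$ with $L\in\Gamma(p)$ pairwise intersect trivially, and their union $V_p$ is a subgroup of $A_p$ of order $b^2$.
\end{lemma}
\begin{proof}
Write $|A_{pL}|=\sigma b$. By Lemma~\ref{lem:orbits}, the stabilizer of $v_3$ in $A_{v_0v_1}$ has order $\sigma$ for every $3$-arc. If $\sigma>1$, we may assume by duality that $s\le t$. Then Corollary~\ref{cor:eig} with $R=A_p$ gives $b=s$. So $\sigma=1$ or $b=s$.

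Let $L,M$ be distinct lines through $p$, let $x\in L\setminus\{p\}$, and let $c\in A_{pM}$ fix $x$. Then $c\in D_L$: either $\sigma=1$ and $c=1$, or the abelian group $A_p$ is transitive on $L\setminus\{p\}$. By (A3), $c$ commutes with $A_L$. It also commutes with $A_M$, so the set $\{N\in\Gamma(p):c\in A_{pN}\}$ is invariant under both groups. Their only fixed lines in $\Gamma(p)$ are $L$ and $M$ respectively. Lemma~\ref{lem:gleason} gives $c\in A_{pL}$. We have shown that
\begin{equation}\label{eq:stab}
(A_{pM})_x=A_{pL}\cap A_{pM},\qquad |A_{pL}\cap A_{pM}|=\sigma .
\end{equation}

Put $J=A_{pL}\cap A_{pM}$ and $\Sigma=\{L\}\cup M^{A_L}$. For $h\in A_L$, the group $A_{pM^h}=(A_{pM})^h$ contains $J$, and it lies in $A_{pM}A_{pL}$ by (A2). By \eqref{eq:stab}, the $b+1$ groups $A_{pN}$ with $N\in\Sigma$ pairwise intersect in exactly $J$. Their union has $\sigma+(b+1)(\sigma b-\sigma)=\sigma b^2$ elements, so it equals $A_{pL}A_{pM}$.

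Since $L,M$ were arbitrary, the union $V_p$ of all the groups $A_{pN}$ is closed under multiplication. By \eqref{eq:stab}, the stabilizer of $x$ in $V_p$ is $A_{pL}$. So $|V_p|=\sigma b^2$, and $V_p$ is already covered by the groups $A_{pN}$ with $N\in\Sigma$. For any $N\in\Gamma(p)$, an element of $A_{pN}$ pointing to $N$ lies in no other group $A_{pN'}$. Hence $\Sigma=\Gamma(p)$ and $t=b$. Moreover $J$ fixes every line through $p$ pointwise, so $J\le E_p=1$ and $\sigma=1$.

For $\sigma=1$ we made no assumption on $s$ and $t$, so the dual argument gives $s=b$.
\end{proof}

The local structure is now that of $\mathsf{PSL}_3(q)$ acting on its plane, where $q=b=s=t$ is a power of $r$. It does occur in a quadrangle, namely for the alternating group of degree $6$ acting on $\mathcal{W}(3,2)$. We show that this is the only possibility. Fix a point $p$, write $V=V_p$, and let $X\le G_p$ be generated by the groups $A_{xL}$ with $L\in\Gamma(p)$ and $x\in L$. Then $V\unlhd X$. By Lemmas \ref{lem:orbits} and \ref{lem:spread}, $A_{v_0v_1}$ acts regularly on $\Gamma(v_2)\setminus\{v_1\}$ for every $2$-arc $(v_0,v_1,v_2)$.

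\begin{lemma}\label{lem:SL}
We have $X/V\cong\SL_2(q)$.
\end{lemma}
\begin{proof}
The groups $A_{pL}$ form a spread of $V$, and so define a translation plane of order $q$. For $x\in L\setminus\{p\}$, the group $A_{xL}$ centralizes $A_{pL}$ and $V/A_{pL}$, and it is transitive on the other $q$ components. So it induces the full group of shears with axis $A_{pL}$. Conjugating by translations, we see that the plane is $(P,P)$-transitive for every point $P$ at infinity. A finite plane with two such points is Desarguesian, by the theorems of Skornyakov--San Soucie and Artin--Zorn (see \cite[Chapter~VI]{HP}, and dualize). In the Desarguesian plane these shears generate $\SL_2(q)$. Thus $X/C_X(V)\cong\SL_2(q)$.

Let $c\in C_X(V)$. Then $c\in D_p$, as $c$ fixes each component. Take distinct lines $L,M$ through $p$, and points $x\in L$, $y\in M$ other than $p$. After multiplying $c$ by an element of $A_{pL}A_{pM}$, we may assume that $c$ fixes $x$ and $y$. Since $c$ commutes with $V$, it fixes $L$ and $M$ pointwise. Also $[c,A_{xL}]\le A_{xL}\cap D_p=1$, and $A_{xL}$ is transitive on $\Gamma(p)\setminus\{L\}$. So $c$ fixes every line through $p$ pointwise, that is, $c\in E_p=1$. Hence $C_X(V)=V$.
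\end{proof}

We now complete the proof of Theorem~\ref{thm:without}. For each $L\in\Gamma(p)$, the group $V$ acts regularly on the $q^2$ lines other than $L$ that meet $L\setminus\{p\}$. So $V$ has exactly $q$ orbits on the points opposite $p$, and each orbit meets each line at distance $3$ from $p$ exactly once. In particular, no two points of an orbit are collinear.

A nontrivial element of $A_{pL}$ therefore fixes exactly the $q+1$ points of $L$, and the other points that it maps to collinear points are the $q^2$ points of $p^\perp\setminus L$. By (F3),
\[
(q+1)^2+q^2\equiv q^2+1\pmod{2q},
\]
so $q$ is even.

For a $3$-arc $(p,L,x,N)$, the group $A_{xL}\le X$ is transitive on $N\setminus\{x\}$. So $X/V\cong\SL_2(q)$ permutes the $q$ orbits of $V$ transitively. For even $q\ge4$, the group $\SL_2(q)$ has no subgroup of index $q$, by a theorem of Galois \cite[II.8.28]{Huppert}. Hence $q=2$, and $\cS\cong\mathcal{W}(3,2)$ by \cite[5.2.3]{FGQ}. This quadrangle has nontrivial symmetries, while $G$ is its full automorphism group. This contradiction proves Theorem~\ref{thm:without}, and with it the First Main Result.\qed

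\section{The general problem for root elations}\label{sec:general}

We restate the Second Main Result in our notation.

\begin{theorem}\label{thm:general}
If $U(L,p,M)\ne1$ for every point $p$ and all distinct lines $L,M$ through $p$, then $\cS$ is classical.
\end{theorem}

We assume this hypothesis throughout the section. We shall show that either every point is the center of a nontrivial symmetry, or $G$ is flag-transitive. Call $(x,L)$ an \emph{$r$-flag} if all atoms of all groups $U(L,x,M)$, with $M\in\Gamma(x)\setminus\{L\}$, have order $r$.

\begin{lemma}\label{lem:rflag}
Let $p$ be a point.
\begin{enumerate}
\item[(a)] If $O_r(D_p)$ moves a point $x\in p^\perp$, then $(x,px)$ is an $r$-flag.
\item[(b)] If $x,y\in p^\perp$ are opposite, and $(x,px)$ and $(y,py)$ are $r$-flags, then $y\in x^{G_p}$.
\item[(c)] If $E_p=1$, then every atom of every group $U(L,p,M)$ has prime order.
\end{enumerate}
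\end{lemma}
\begin{proof}
Part (a) follows from Lemma~\ref{lem:atom}(b). For (b), take $z\in\{x,y\}^\perp\setminus\{p\}$. The nontrivial $r$-group $O_r(U(px,x,zx))$ fixes $p$ and $z$, and its only fixed point in $\{p,z\}^\perp$ is $x$. There is a similar group for $y$, so Lemma~\ref{lem:gleason} applies.

For (c), an atom $C$ of $U(L,p,M)$ moves some point $x\in p^\perp$. Put $N=px$. As $U(L,p,M)\unlhd D_p$, the group $C$ is an atom of $G_{pN}$, and it is not contained in $D_N$. If $C$ were nonabelian, it would centralize $D_N$. But $D_N$ contains a root elation pointing to $x$, so $C$ would fix $x$ by Lemma~\ref{lem:point}(b).
\end{proof}

\begin{lemma}\label{lem:Omega}
Let $p$ be a point with $E_p=1$ and $O_r(D_p)\ne1$. Let $\Omega_p$ be the set of lines through $p$ that are not fixed pointwise by $O_r(D_p)$.
\begin{enumerate}
\item[(a)] The set $\Omega_p$ is a $G_p$-orbit. A line $N\in\Gamma(p)$ lies in $\Omega_p$ if and only if some $r$-subgroup of $G_p$ fixes $N$ and no other line through $p$.
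\item[(b)] If $N\in\Omega_p$, then $O_r(K_{pN})\ne1$, and $(x,N)$ is an $r$-flag for all $x\in N\setminus\{p\}$.
\item[(c)] The group $G_p$ is transitive on the points other than $p$ on the lines of $\Omega_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $\Omega_p$ is nonempty and $G_p$-invariant. Let $N\in\Omega_p$, and let $d\in O_r(D_p)$ move $x_1\in N$. By Lemma~\ref{lem:rflag}(a), $O_r(D_N)$ contains a root elation $g$ pointing to $x_1$. It fixes no line through $p$ except $N$, so (a) follows from Lemma~\ref{lem:gleason}. Moreover $[g,d]\ne1$ by Lemma~\ref{lem:point}(b), and this commutator lies in $O_r(K_{pN})$.

Suppose that $(x,N)$ is not an $r$-flag for some $x\in N\setminus\{p\}$. Take an atom of some $U(N,x,N')$ whose order is not $r$, and an element $c$ of prime order in it. By Lemma~\ref{lem:atom}(b), $c$ centralizes $O_r(D_p)$. It fixes no line through $p$ except $N$. By Lemma~\ref{lem:gleason}, the $G_p$-conjugates of $c$ generate a group that is transitive on $\Omega_p$, and this group centralizes $O_r(D_p)$. So $O_r(K_{pN})$ fixes every line of $\Omega_p$ pointwise. It fixes the other lines through $p$ pointwise by the definition of $\Omega_p$. This gives $O_r(K_{pN})\le E_p=1$, a contradiction, and proves (b).

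A root elation pointing to a point of $p^\perp\setminus N$ moves $N$, so $|\Omega_p|\ge2$. Now (c) follows from (b) and Lemma~\ref{lem:rflag}(b).
\end{proof}

We are ready to prove Theorem~\ref{thm:general}. By Theorem~\ref{thm:with} we may assume that $E_p=1$ for some point $p$. By Lemma~\ref{lem:rflag}(c) there is a prime $r$ with $O_r(D_p)\ne1$. Take $N\in\Omega_p$ and $x\in N\setminus\{p\}$.

\emph{Step 1: $E_x=1$.} Suppose not. As $(x,N)$ is an $r$-flag, there is a nontrivial $g\in O_r(E_x)$. By Lemma~\ref{lem:Omega}(c), some $d\in O_r(D_p)$ moves $x$. The commutator $g^{-1}g^d$ lies in $O_r(D_p)$. By Lemma~\ref{lem:product}, whose proof involves only the two given symmetries, it fixes no point off $N$. So $\Omega_p=\Gamma(p)$, and $(y,py)$ is an $r$-flag for all $y\in p^\perp\setminus\{p\}$.

An atom of a group $U(N,p,M)$ has prime order and moves some such $y$. By Lemma~\ref{lem:rflag}(a) its order is $r$. Thus $(p,N)$ is an $r$-flag too, and so all flags on $N$ are $r$-flags. Choose $h\in G_x$ with $N^h\ne N$, for instance a root elation pointing to a point of $x^\perp\setminus N$, and choose $x_1\in N\setminus\{p,x\}$. Lemma~\ref{lem:rflag}(b), applied at $x$, shows that $p$ and $x_1^h$ are in the same $G$-orbit. But $x_1\in x^G$ by Lemma~\ref{lem:Omega}(c), and $E_x\ne1=E_p$. This is a contradiction.

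\emph{Step 2: $G_N$ is transitive on $N$.} Since $(x,N)$ is an $r$-flag, $O_r(D_x)\ne1$. So Lemma~\ref{lem:Omega} applies to $x$ as well. For $x_1\in N\setminus\{p,x\}$, the $r$-flag $(x_1,N)$ provides an $r$-group that fixes $N$ and no other line through $x$. Hence $N\in\Omega_x$. By Lemma~\ref{lem:Omega}(c), $G_{xN}$ is transitive on $N\setminus\{x\}$ and $G_{pN}$ is transitive on $N\setminus\{p\}$.

\emph{Step 3: $\Omega_p=\Gamma(p)$.} Suppose that $M\in\Gamma(p)\setminus\Omega_p$. Let $y\in M\setminus\{p\}$, and let $C$ be an atom of a group $U(M,y,M')$. By Lemma~\ref{lem:Omega}(a) we have $|C|\ne r$, so $C$ centralizes $O_r(D_p)$ by Lemma~\ref{lem:atom}(b). As $C$ moves $N$, the group $A_{pN}$ fixes a second line of $\Omega_p$ pointwise. Also $A_{pN}\ne1$ by (A1). By Step 2 and Lemma~\ref{lem:alpha}, $A_{pN}$ fixes every line of $\Omega_p$ pointwise. Therefore $A_{pN}\le E_p=1$, a contradiction.

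By Steps 2 and 3, the $G$-orbit of the flag $(p,N)$ contains every flag that shares a vertex with one of its members. As $\Gamma$ is connected, $G$ is flag-transitive. The First Main Result now shows that $\cS$ is classical.\qed

\begin{remark}
The classical quadrangles with a nontrivial symmetry about a point are $\mathcal{W}(3,q)$, $\cH(3,q^2)$ and $\cH(4,q^2)$; see \cite[Section~2.1]{FT}. So Theorem~\ref{thm:with} gives exactly the list in Ealy's conjecture. We do not know whether $\cS$ must be classical if one assumes only that every flag kernel is nontrivial.
\end{remark}

\section{Applications to locally primitive generalized quadrangles}\label{sec:app}

The First Main Result restricts the stabilizers in any counterexample to Kantor's conjecture.

\begin{corollary}\label{cor:kantor}
Let $\cS$ be a nonclassical finite thick flag-transitive generalized quadrangle of order $(s,t)$, and let $(p,L)$ be a flag. Then the following hold.
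\begin{enumerate}
\item[(a)] The group $G_{pL}$ acts faithfully on the $s+t$ other elements incident with $p$ or $L$.
\item[(b)] The groups $D_p$ and $D_L$ commute. The first acts faithfully on the points of $L$, and the second on the lines through $p$.
\item[(c)] The quadrangle $\cS$ has no nontrivial root elation of either type.
\end{enumerate}
\end{corollary}
\begin{proof}
We have $K_{pL}=1$ by the First Main Result. This group is the kernel of each of the actions in (a) and (b), and it contains $[D_p,D_L]$. Every root elation lies in a flag kernel.
\end{proof}

Suppose now that a group acts locally primitively on the incidence graph of a nonclassical finite thick quadrangle. Using van Bon's form of the Thompson--Wielandt theorem \cite{vanBon}, Feng and Thas \cite[Section~7]{FT} showed that either the flag kernel in this group is trivial, or it is a nontrivial $r$-group and the generalized Fitting subgroups of the point, line and flag stabilizers are $r$-groups. Corollary~\ref{cor:kantor} eliminates the second alternative. Together with \cite{BFL}, which does depend on CFSG, it reduces Kantor's conjecture to quadrangles whose automorphism group has trivial flag kernels and is imprimitive on points or on lines.

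\end{document}
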